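\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[]{Vanishing heat conductivity for anharmonic chains without disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Our subject is the one dimensional chain of pinned oscillators
\begin{equation}\label{chain}
\dot q_j=p_j,\qquad
\dot p_j=-V'(q_j)+U'(q_{j+1}-q_j)-U'(q_j-q_{j-1}),\qquad j\in\Z/N\Z .
\end{equation}
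It is Hamiltonian and translation invariant, and it contains neither noise nor random coefficients. The energy $H=\sum_je_j$ is locally conserved: $\dot e_j=J_{j-1}-J_j$, where
\[
e_j=\tfrac12p_j^2+V(q_j)+U(q_j-q_{j-1}),\qquad J_j=-p_j\,U'(q_{j+1}-q_j).
\]
Let $\PP_N$ be the Gibbs measure, proportional to $e^{-\beta H}dp\,dq$, and put
\begin{equation}\label{sigma}
\sigma^2(t)=\limsup_{N\to\infty}\frac1N\,\E_N\Big(\int_0^t\sum_jJ_j(s)\,ds\Big)^2 .
\end{equation}
The Green--Kubo formula defines the heat conductivity as
\[
\kappa=\beta^2\lim_{t\to\infty}\frac{\sigma^2(t)}{2t}.
\]
(The symmetrized current differs from $J_j$ by a time derivative and gives the same $\kappa$.)

When $U$ and $V$ are quadratic, $\sigma^2(t)$ grows like $t^2$ and $\kappa=\infty$. For anharmonic $V$ one expects $0<\kappa<\infty$. To prove even that $\kappa$ exists and is finite is a long-standing problem \cite{BLR,LLP}, and to our knowledge this has not been done for any chain \eqref{chain} with smooth potentials and nonconstant $U$. Finite conductivity is known when noise is added \cite{BO}, and the heat equation has been derived in the presence of an external chaotic force \cite{CLO}. For certain chains with coupling $\epsilon\to0$, with or without disorder, transport is smaller than every power of $\epsilon$ \cite{H,DH1}. In the absence of noise these bounds hold for a finite time only.

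The bounds $\sigma^2(t)=o(t)$ valid for all time that we know of rely on quenched disorder. They concern classical chains with sparse interactions \cite{DHO} and strongly disordered quantum chains \cite{DGHP}. Without disorder, it has been argued that mobile hot spots restore transport \cite{DH2}. This leaves a second question: can a translation invariant chain be subdiffusive?

We exhibit chains for which $\kappa$ is finite and, in fact, zero. Let $V_0\ge0$ and $U\ge0$ be any nonconstant polynomials of degree at most $2k$, with $U$ even. Let
\begin{equation}\label{V}
V(q)=V_0(q)+\eta\sin^2\theta(q),
\end{equation}
where $\eta>0$ is arbitrary and $\theta\in C^\infty(\R)$ satisfies
\begin{equation}\label{theta}
\theta'(q)\ge e^q,\qquad 0\le\theta''(q)\le\theta'(q)^2\qquad\text{for all large positive }q.
\end{equation}

\begin{theorem}\label{T1}
For every $\beta>0$ there is $C=C(\beta,U,V)$ such that
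\begin{equation}\label{main}
\sigma^2(t)\le\big(e^{n^{2k}}\log t\big)^C
\end{equation}
whenever $t\ge3$, $n\ge C$ and $\theta'(n)\ge t$. In particular, for large $t$ and a larger $C$,
\begin{align*}
\sigma^2(t)&\le e^{C\sqrt{\log t}}&&\text{if }\ \theta(q)=\exp(q^{4k}),\\
\sigma^2(t)&\le(\log t)^C&&\text{if }\ \theta(q)=\exp\exp(q^{2k}).
\end{align*}
In both cases $V$ is real analytic, and $\kappa=0$ at every temperature.
\end{theorem}

Thus every pinned polynomial chain of this type, the harmonic one included, is turned into an insulator by an analytic change of $V$ that is uniformly as small as we like. The same holds far from equilibrium.

\begin{theorem}\label{T2}
Let $\theta(q)=\exp(q^{4k})$, and let $\beta(\cdot)$ be a positive continuous function on $\R/\Z$. Give the initial data the law proportional to $\exp(-\sum_j\beta(j/N)e_j)\,dp\,dq$. There is $c>0$ such that, for every $\varphi\in C(\R/\Z)$,
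\[
\sup_{0\le t\le\exp(c\log^2N)}\Big|\frac1N\sum_j\varphi(j/N)\big(e_j(t)-e_j(0)\big)\Big|\longrightarrow0
\]
in probability as $N\to\infty$.
\end{theorem}

In particular the energy profile does not move on the diffusive time scale $N^2$.

Oscillations of the potential are not essential to the mechanism. Consider the lattice nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\dot\psi_j=\epsilon(\psi_{j-1}+\psi_{j+1})+\exp(|\psi_j|^{2a})\,\psi_j,\qquad j\in\Z/N\Z,
\end{equation}
with $a\in\{1,2\}$ and any $\epsilon\in\R$. Here we take $e_j=|\psi_j|^2$ and $J_j=-2\epsilon\im(\bar\psi_j\psi_{j+1})$. We let $\PP_N$ be the infinite temperature state, in which the $\psi_j$ are independent centered complex Gaussians with $\E|\psi_j|^2=\rho$. It is invariant by Liouville's theorem and conservation of $\sum e_j$. Define $\sigma^2$ by \eqref{sigma}.

\begin{theorem}\label{T3}
If $a=1$ and $\rho>12$, then $\sigma^2(t)\le C_\nu t^{12/\rho+\nu}$ for all $\nu>0$ and $t\ge3$. If $a=2$, then $\sigma^2(t)\le e^{C\sqrt{\log t}}$ for every $\rho>0$ and $t\ge3$, with $C=C(\rho,\epsilon)$. In both cases the diffusion constant is zero.
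\end{theorem}

The proofs use the barrier method of Wang and Zhang \cite{WZ}, which has its origin in \cite{BW}. One performs a normal form only near a well chosen site, where it makes the flux of a conserved quantity very small. A suitable site is a rare event, so its location is allowed to vary. In \cite{WZ} the barrier is supplied by a random potential and does not change with time. Here it is supplied by the state of the chain. It is a single oscillator of very high frequency, and we must show that its neighbors do not destroy it. The same normal form takes care of both the flux and the lifetime. The barrier improves so quickly as it becomes rarer that a new one can be chosen for each $t$, and this gives bounds for all time at fixed parameters.

Several other ingredients are borrowed. That rare insulating regions cause subdiffusion is the Griffiths mechanism \cite{A}, made rigorous for static barriers in \cite{DHO}. Writing the current as a time derivative plus a small remainder, with a smooth cutoff at resonances, follows \cite{H,DH1}. The decoupling of a fast oscillator is classical \cite{BGG} and was used for chains in \cite{HM}. The long life of tall breathers in the lattice Schr\"odinger equation was studied numerically in \cite{I}.

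We should be clear about the limits of these results. The perturbation in \eqref{V} is small, but its derivative is unbounded, and the proof depends on this. The states in Theorem \ref{T3} have infinite mean Hamiltonian per site. We do not obtain Fourier's law with a positive conductivity, and the finiteness of $\kappa$ for polynomial $V$ remains open. On the other hand, \eqref{theta} allows $V=V_0$ on any given bounded interval. So the positivity of $\kappa$ cannot be deduced from the growth of $V$ together with its behavior on a bounded set.

\section{Structure of the transformed current}

This section applies to both \eqref{chain} and \eqref{NLS}. Let $\cL$ denote the time derivative along the flow, so that $\cL e_j=J_{j-1}-J_j$. We call a function \emph{local of range} $R$ if it is continuous, polynomially bounded, and depends on at most $R$ consecutive sites. If $A=A_0$ is local, $A_j$ denotes its translate by $j$.

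Let $\PP$ be the limit of $\PP_N$ as $N\to\infty$, and let $\|\cdot\|_s$ be the norm of $L^s(\PP)$. We use only two properties of the measure besides invariance. The first is $\E_NJ_j=0$, which is clear in both models. The second is that, for $A$ local of range $R$,
\begin{equation}\label{var}
\limsup_{N\to\infty}\frac1N\Var_N\Big(\sum_jA_j\Big)\le CR\,\|A\|_2^2 ,
\end{equation}
with $C$ independent of $A$ and $R$. For \eqref{NLS} this follows from independence. For \eqref{chain} it is Lemma \ref{Lvar} below.

A barrier is described by two smooth functions: a corrector $u_j$, and a function $g_j$ with values in $[0,1]$ which indicates that site $j$ is blocked. Put
\begin{equation}\label{tilde}
r_j=J_j-\cL u_j,\qquad \tilde e_j=e_j+u_j-u_{j-1},\qquad\text{so that}\qquad \cL\tilde e_j=r_{j-1}-r_j .
\end{equation}
Thus $r_j$ is the current of the transformed density $\tilde e_j$. We require $u_j,r_j,g_j,\cL g_j$ to be local and to depend only on the sites $l$ with $|l-j|\le2$. For some $s\in(2,4]$, with $\frac1s+\frac1{s'}=\frac12$, and some integer $R\ge1$, we further require
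\begin{gather}
\|e_0\|_{s'}+\|u_0\|_{s'}+\|r_0\|_{s'}\le M,\label{B1}\\
\|g_0r_0\|_s+\|\cL g_0\|_s\le\delta,\label{B2}\\
\E\prod_{l=0}^{R-1}(1-g_l)\le\delta^s.\label{B3}
\end{gather}
Condition \eqref{B2} says that a barrier leaks slowly and changes slowly. Condition \eqref{B3} says that one is almost always found within distance $R$.

\begin{proposition}\label{P}
Under \eqref{B1}--\eqref{B3}, for all $t\ge0$,
\[
\sigma^2(t)\le C(1+M)^2\big(R^3+t^2\delta^2R^5\big).
\]
\end{proposition}

\begin{proof}
We move the current from site $0$ to the first barrier on its right. Let $P_0=1$ and $P_l=\prod_{i=0}^{l-1}(1-g_i)$, so that $P_{l+1}-P_l=-P_lg_l$. By \eqref{tilde} and summation by parts,
\[
\sum_{l=1}^RP_l\,\cL\tilde e_l=r_0-\sum_{l=0}^{R-1}P_l\,g_lr_l-P_Rr_R .
\]
Hence $J_0=\cL\Phi_0+\Psi_0$, where
\[
\Phi_0=u_0+\sum_{l=1}^RP_l\tilde e_l,\qquad
\Psi_0=\sum_{l=0}^{R-1}P_l\,g_lr_l+P_Rr_R-\sum_{l=1}^R\tilde e_l\,\cL P_l .
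\]
Both functions are local of range $R+5$. We have $0\le P_l\le1$ and $|\cL P_l|\le\sum_{i<R}|\cL g_i|$. Moreover $\|P_R\|_s\le\delta$ by \eqref{B3}, and $\|\tilde e_l\|_{s'}\le2M$. H\"older's inequality gives
\begin{equation}\label{norms}
\|\Phi_0\|_2\le3MR,\qquad \|\Psi_0\|_2\le R\delta+M\delta+2MR^2\delta .
\end{equation}
On a ring with $N>R+5$ we translate, sum and integrate:
\[
\int_0^t\sum_jJ_j\,ds=\sum_j\Phi_j(t)-\sum_j\Phi_j(0)+\int_0^t\sum_j\Psi_j\,ds .
\]
Taking expectations and using invariance, we find $\E_N\Psi_j=0$. By invariance again, the $L^2(\PP_N)$ norm of the left side is at most
\[
2\Big(\Var_N\sum_j\Phi_j\Big)^{1/2}+t\Big(\Var_N\sum_j\Psi_j\Big)^{1/2}.
\]
The proposition now follows from \eqref{var} and \eqref{norms}.
\end{proof}

\section{Construction and estimates of the normal forms}

From now on $c$ and $C$ denote positive constants which may depend on the model and on the temperature or density. They never depend on $N$, $t$, or the parameters $n$ and $K$ below. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$.

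\medskip
\noindent\textbf{The oscillator chain.}
Let $n$ be large and put
\[
w=\pi/\theta'(n)\le\pi e^{-n}.
\]
In the region where \eqref{theta} holds, we call the interval
\[
W_l=\{q:|\theta(q)-l\pi|\le\pi/2\},\qquad l\in\Z,
\]
a \emph{well}, and we define its center $c_l$ by $\theta(c_l)=l\pi$. Let $W$ be the union of the wells contained in $[n,n+1]$. Since $\theta'$ is nondecreasing, every well meeting $[n+w,n+1]$ has length at most $w$. So $W$ is an interval of length at least $\frac12$. By \eqref{theta}, $0\le d\log\theta'/d\theta\le1$. Hence
\begin{equation}\label{dist}
\max_{W_l}\theta'\le e^\pi\min_{W_l}\theta' .
\end{equation}

Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta(x)=1$ for $|x|\le\pi/3$ and $\zeta(x)=0$ for $|x|\ge2\pi/5$. Define
\[
D(q)=(q-c_l)\,\zeta(\theta(q)-l\pi)\quad\text{if }q\in W_l\subset W,\qquad D(q)=0\quad\text{if }q\notin W .
\]
This smooth function measures the displacement from the bottom of the well. Using \eqref{dist} for the second bound, we have
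\begin{equation}\label{D}
|D|\le w,\qquad |D'|\le C,\qquad D'=1\ \text{ on }\ W\cap\{\sin^2\theta\le\tfrac34\}.
\end{equation}

We separate the fast motion in the well from the remaining force:
\[
E_j=\tfrac12p_j^2+\eta\sin^2\theta(q_j),\qquad
F_j=-V_0'(q_j)+U'(q_{j+1}-q_j)-U'(q_j-q_{j-1}).
\]
Then $\cL E_j=p_jF_j$. Since $F_j$ depends on positions only, both $F_j$ and $\cL F_j$ are polynomials which do not involve $\theta$.

Each of $J_j$ and $\cL E_j$ contains the fast factor $p_j$, and inside a well $p_j=\cL D(q_j)$. We therefore set
\[
u_j=-D(q_j)\,U'(q_{j+1}-q_j),\qquad \tilde E_j=E_j-D(q_j)F_j .
\]
Differentiation gives the exact identities
\begin{align}
r_j&=(1-D'(q_j))\,J_j+D(q_j)\,U''(q_{j+1}-q_j)(p_{j+1}-p_j),\label{r}\\
\cL\tilde E_j&=(1-D'(q_j))\,p_jF_j-D(q_j)\,\cL F_j .\label{LE}
\end{align}
Finally let
\begin{equation}\label{g}
g_j=\mathbf 1_W(q_j)\,\chi(\tilde E_j/\eta).
\end{equation}
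When $q_j$ is near an endpoint of $W$, we have $D(q_j)=0$ and $\tilde E_j\ge\eta\sin^2(2\pi/5)>\eta/2$. So $g_j$ vanishes there, and $g_j$ is smooth.

\begin{lemma}\label{Lpoint}
There is a polynomial $Q_j$ in the variables at the sites $j-1,j,j+1$, independent of $n$, such that
\[
|u_j|+|r_j|\le Q_j,\qquad |g_jr_j|+|\cL g_j|\le wQ_j .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{D} and \eqref{r}. Both $g_j$ and $\cL g_j$ vanish unless $q_j\in W$ and $\tilde E_j\le\eta/2$, so assume these two conditions. If $D'(q_j)\ne1$, then $E_j>3\eta/4$ by \eqref{D}. In that case
\[
w|F_j|\ge D(q_j)F_j=E_j-\tilde E_j>\eta/4 .
\]
Hence $|1-D'(q_j)|\le Cw|F_j|$ in all cases. Insert this and $|D|\le w$ in \eqref{r} and \eqref{LE}, and use $|\cL g_j|\le C|\cL\tilde E_j|$.
\end{proof}

We say that particle $j$ is \emph{trapped} on the event
\[
\cT_j=\{q_j\in W,\ E_j\le\eta/8\}.
\]
If also $|q_{j\pm1}|\le n$, then $|D(q_j)F_j|\le Cn^{2k}e^{-n}\le\eta/8$ for large $n$. Therefore
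\begin{equation}\label{G}
g_j=1\quad\text{on}\quad G_j:=\cT_j\cap\{|q_{j-1}|\le n,\ |q_{j+1}|\le n\}.
\end{equation}

The next lemma shows that a trapped particle blocks the current whatever the rest of the chain does, provided that the total energy is of order $N$.

\begin{lemma}\label{Ldet}
For every $B\ge1$ there is $c_B>0$ with the following property. Suppose that $H\le BN$, that $\cT_j$ holds at time $0$, and that $T\ge1$ satisfies $wN^{3/2}T\le c_B$. Then
\[
\Big|\int_0^tJ_j\,ds\Big|\le1\qquad\text{for }0\le t\le T .
\]
\end{lemma}

\begin{proof}
All terms of $H$ are nonnegative. Also $|V_0'|+|V_0''|\le C(1+V_0)$, and the same holds for $U$. By conservation of energy we have, at all times,
\[
|p_l|\le C_BN^{1/2},\qquad |V_0'|+|V_0''|+|U'|+|U''|\le C_BN,
\]
where the potentials are evaluated at any site or bond. Hence $|F_j|\le C_BN$ and $|\cL F_j|\le C_BN^{3/2}$.

As long as $E_j\le\eta/2$, we have $\sin^2\theta(q_j)\le\frac12$. During that time $q_j$ stays in its initial well and $D'(q_j)=1$. Integrating \eqref{LE}, we get
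\[
|E_j(t)-E_j(0)|\le2w\sup|F_j|+wt\sup|\cL F_j|\le C_BwN^{3/2}T\le\eta/4
\]
for $t\le T$, if $c_B$ is small. By continuity $E_j\le3\eta/8$ on all of $[0,T]$. On this interval \eqref{r} gives $|r_j|\le C_BwN^{3/2}$, and $|u_j|\le C_BwN$. Since $J_j=\cL u_j+r_j$, the lemma follows after decreasing $c_B$.
\end{proof}

\medskip
\noindent\textbf{The Schr\"odinger equation.}
Write
\[
\omega_j=\exp(e_j^a),\qquad \Delta_j=\omega_j-\omega_{j+1},\qquad \Sigma_j=\omega_j+\omega_{j+1},\qquad z_j=\bar\psi_j\psi_{j+1}.
\]
Then $\Sigma_j\ge2$ and $|\Delta_j|\le\Sigma_j$. From \eqref{NLS},
\[
\cL\re z_j=-\Delta_j\im z_j+\epsilon Y_j,\qquad Y_j=\im(\bar\psi_j\psi_{j+2}-\bar\psi_{j-1}\psi_{j+1}).
\]
We regularize the small divisor $\Delta_j$ at the scale $\Sigma_j^{1/2}$. Let
\[
h_j=\frac{\Delta_j}{\Delta_j^2+\Sigma_j},\qquad \mu_j=\frac{\Sigma_j}{\Delta_j^2+\Sigma_j},\qquad u_j=2\epsilon\,h_j\re z_j .
\]
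Since $1-h_j\Delta_j=\mu_j$, we obtain
\begin{equation}\label{rN}
r_j=\mu_jJ_j-2\epsilon^2h_jY_j-2\epsilon\,(\re z_j)\,\cL h_j .
\end{equation}

Put $\Lambda_j=1+\sum_{|l-j|\le2}e_l$. We have $|h_j|\le\mu_j\le1$. The derivatives of $h_j$ with respect to $\Delta_j$ and $\Sigma_j$ are at most $(\Delta_j^2+\Sigma_j)^{-1}$ in absolute value. From $\cL\omega_l=ae_l^{a-1}\omega_l\,\cL e_l$ we get $|\cL\Delta_j|+|\cL\Sigma_j|\le C\Sigma_j\Lambda_j^2$. Hence $|\cL h_j|\le C\mu_j\Lambda_j^2$, and
\begin{equation}\label{rb}
|r_j|\le C\mu_j\Lambda_j^3 .
\end{equation}
Furthermore $|h_j|\le\frac12\Sigma_j^{-1/2}$ and $|z_j|\le1+\log\Sigma_j$. So $u_j$ is bounded, and
\[
|\tilde e_j-e_j|\le C_0
\]
for a constant $C_0$.

For large $K$ we define
\[
g_j=1-\chi(\tilde e_j-K).
\]
By \eqref{tilde}, $|\cL g_j|\le C(|r_{j-1}|+|r_j|)$. Both $g_j$ and $\cL g_j$ vanish when $e_j<K-C_0$. Therefore
\begin{gather}
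|g_jr_j|+|\cL g_j|\le C\,\mathbf 1_{\{e_j\ge K-C_0\}}\big(\mu_{j-1}\Lambda_{j-1}^3+\mu_j\Lambda_j^3\big),\label{gN}\\
g_j=1\quad\text{if}\quad e_j\ge K+C_0+1 .\label{g1}
\end{gather}

\section{Measure estimates}

We begin with the Gibbs measure of \eqref{chain}. The momenta are independent Gaussians, independent of the positions. The positions are described by the symmetric kernel
\[
\cK(x,y)=\lambda^{-1}b(x)\,e^{-\beta U(x-y)}\,b(y),\qquad b=e^{-\beta V/2},
\]
where $\lambda$ is chosen so that $\|\cK\|=1$ on $L^2(\R)$. This kernel is strictly positive and Hilbert--Schmidt. We apply to $\cK^2$ the Perron--Frobenius theorem \cite[Theorem XIII.43]{RS}: if the norm of a bounded, positive, positivity improving operator is an eigenvalue, then it is simple and has a strictly positive eigenvector. It follows that $\cK\phi=\phi$ for some $\phi>0$ of norm one, and that $\cK$ has norm at most some $\gamma\in(0,1)$ on $\phi^\perp$.

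Since $\|\cK(x,\cdot)\|_{L^2}\le Cb(x)$, we have $\phi\le Cb$. For the same reason, writing $\cK^m=\cK\,\cK^{m-2}\cK$ when $m\ge2$,
\begin{equation}\label{Km}
|\cK^m(x,y)-\phi(x)\phi(y)|\le C\gamma^mb(x)b(y),\qquad m\ge1 .
\end{equation}
Under the limit measure $\PP$, the positions $(q_1,\dots,q_m)$ have density
\[
\phi(q_1)\,\cK(q_1,q_2)\cdots\cK(q_{m-1},q_m)\,\phi(q_m).
\]
They form a stationary Markov chain with finite moments of all orders. Its transition operator $\Pi f=\phi^{-1}\cK(\phi f)$ satisfies
\begin{equation}\label{gap}
\Var(\Pi f)\le\gamma^2\Var f .
\end{equation}

\begin{lemma}\label{Lvar}
The estimate \eqref{var} holds for the chain \eqref{chain}.
\end{lemma}

\begin{proof}
Let $|m|\le N/2$ and let $N$ be large. The sites on which $A_0$ and $A_m$ depend leave free an arc of at least $N/3$ bonds. Integrating over this arc produces a power of $\cK$, which we replace by $\phi\otimes\phi$ using \eqref{Km}. The remaining factors are a bounded number of copies of $\cK$ and at most one further power of $\cK$. Each of them is at most $Cb\otimes b$. Since $A$ is polynomially bounded and $\int\cK^N(x,x)\,dx=1+O(\gamma^N)$, we get
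\[
\E_N(A_0A_m)=\E(A_0A_m)+O_A(\gamma^{N/3}),\qquad \E_NA=\E A+O_A(\gamma^{N/3}),
\]
uniformly in $m$. So the left side of \eqref{var} is at most $\sum_m|\operatorname{Cov}(A_0,A_m)|$. By the Markov property and \eqref{gap}, each term is at most $\gamma^{\max(|m|-R,0)}\|A\|_2^2$. Summing over $m$ gives \eqref{var}.
\end{proof}

\begin{lemma}\label{Ltrap}
Consider $\PP$, or the initial law of Theorem \ref{T2}. There is $C_1$ such that, for large $n$, the conditional probability of $\cT_j$ given all other sites is at least $e^{-C_1n^{2k}}$ whenever $|q_{j\pm1}|\le n$.
\end{lemma}

\begin{proof}
The conditional density of $(q_j,p_j)$ is proportional to
\[
\exp\Big(-\beta_j\big(\tfrac12p_j^2+V(q_j)+U(q_j-q_{j-1})\big)-\beta_{j+1}U(q_{j+1}-q_j)\Big),
\]
where the $\beta_j$ lie in a fixed compact subset of $(0,\infty)$. The integral of this function is at most $C$. The event $\cT_j$ contains the set
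\[
\{q_j\in W,\ \sin^2\theta(q_j)\le\tfrac1{16},\ p_j^2\le\eta/8\}.
\]
By \eqref{dist} and $|W|\ge\frac12$, this set has area at least $c$. On it the function above is at least $e^{-Cn^{2k}}$.
\end{proof}

Although a trapped particle is rare, a long enough interval contains one.

\begin{lemma}\label{Lmany}
For large $n$ and all $R\ge1$, the functions \eqref{g} satisfy
\[
\E\prod_{l=0}^{R-1}(1-g_l)\le\exp\big(-c\,e^{-C_1n^{2k}}R\big).
\]
\end{lemma}

\begin{proof}
Let $\pi_0=\PP(G_0)$, with $G_j$ as in \eqref{G}. By Lemma \ref{Ltrap}, $\pi_0\ge\frac12e^{-C_1n^{2k}}$ for large $n$. On $L^2(\phi^2dx)$ define
\[
Sf(x)=\E\big(\mathbf 1_{G_0^c}\,f(q_2)\,\big|\,q_{-2}=x\big).
\]
By the Markov property, the probability that $G_0,G_4,\dots,G_{4(m-1)}$ all fail is $\E(S^m1)\le\|S\|^m$. In view of \eqref{G}, it suffices to prove $\|S\|^2\le1-c\pi_0$.

Let $f$ be real with mean $\bar f$, and let $f_1=\Pi f$. Jensen's inequality and \eqref{gap} give
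\[
\|Sf\|^2\le\E\big(\mathbf 1_{G_0^c}f_1(q_1)^2\big)\le\bar f^2+\gamma^2\Var f-\E\big(\mathbf 1_{G_0}f_1(q_1)^2\big).
\]
The last expectation is nonnegative. Since $f_1^2\ge\frac12\bar f^2-(f_1-\bar f)^2$, it is also at least $\frac12\pi_0\bar f^2-\Var f$. It is therefore at least $\tau(\frac12\pi_0\bar f^2-\Var f)$, where $\tau=(1-\gamma^2)/2$. Hence
\[
\|Sf\|^2\le(1-\tfrac12\tau\pi_0)\bar f^2+(1-\tau)\Var f\le(1-\tfrac12\tau\pi_0)\|f\|^2 .\qedhere
\]
\end{proof}

For \eqref{NLS} we need to know that a high site is rarely resonant with its neighbor. Put $\alpha=1/\rho$, so that $\PP(e_j>x)=e^{-\alpha x}$.

\begin{lemma}\label{Lres}
For large $K$ and $j\in\{-1,0\}$, we have $\E\big(\mu_j^2\,\mathbf 1_{\{e_0\ge K-C_0\}}\big)\le Cm_K$, where
\[
m_K=e^{-(\frac12+2\alpha)K}\quad(a=1,\ \alpha\le1),\qquad m_K=e^{-K^2/4}\quad(a=2).
\]
\end{lemma}

\begin{proof}
By symmetry we may take $j=0$. Condition on $\omega_0=x\ge4$ and write $y=\omega_1$. If $|y-x|\ge x/2$, then $|\Delta_0|\ge\Sigma_0/5$, so $\mu_0\le25/x$. If $|y-x|\le x/2$, then $\mu_0\le Cx/((x-y)^2+x)$, and the integral of $\mu_0^2$ over this range of $y$ is at most $Cx^{1/2}$. On this range the density of $y$ is at most $Cx^{-1-\alpha}$ for $a=1$, and at most $Cx^{-1}$ for $a=2$. Thus
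\[
\E(\mu_0^2\,|\,\omega_0=x)\le Cx^{-\frac12-\alpha}\quad(a=1),\qquad
\E(\mu_0^2\,|\,\omega_0=x)\le Cx^{-\frac12}\quad(a=2).
\]
The event $e_0\ge K-C_0$ has probability $Ce^{-\alpha K}$, and on it $x\ge\exp((K-C_0)^a)$. The lemma follows.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $n$ be large and $\theta'(n)\ge t\ge3$, so that $w\le\pi/t$. Take $s=s'=4$. All moments of $\PP$ are finite. So by Lemma \ref{Lpoint}, \eqref{B1} holds with $M$ independent of $n$, and \eqref{B2} holds with $\delta=C/t$ for some $C\ge1$. By Lemma \ref{Lmany}, \eqref{B3} holds with
\[
R=\big\lceil Ce^{C_1n^{2k}}\log t\big\rceil .
\]
Proposition \ref{P} gives $\sigma^2(t)\le CR^5$, which implies \eqref{main}.

Both examples satisfy \eqref{theta}. For $\theta=\exp(q^{4k})$ we take $n=(\log t)^{1/4k}$. For $\theta=\exp\exp(q^{2k})$ we take $n=(\log\log t)^{1/2k}$. In each case $\theta'(n)\ge\theta(n)=t$ for large $t$, and the stated bounds follow.
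\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We first bound the energy. Let $Z(\beta)$ be the normalization of the initial law. Dropping $U$ gives $Z(\beta/2)\le e^{CN}$. Restricting the integral to $|p_j|,|q_j|\le1$ gives $Z(\beta)\ge e^{-CN}$. The expectation of $\exp(\frac12\sum_j\beta(j/N)e_j)$ equals $Z(\beta/2)/Z(\beta)$. By Chebyshev's inequality there is thus $B\ge1$ such that $H\le BN$ with probability tending to one.

Next we locate barriers. Choose $n$ so that $2C_1n^{2k}=\log N$. Then
\[
e^{-C_1n^{2k}}=N^{-1/2},\qquad w\le\pi\exp\big(-\log^2N/(4C_1^2)\big).
\]
Fix an integer $L$ and divide the ring into $L$ arcs of nearly equal length. Let $\mathcal O$ be the set of odd sites in $[1,N-2]$. Call $j\in\mathcal O$ \emph{available} if $|q_{j\pm1}|\le n$. This depends only on the sites outside $\mathcal O$.

If $H\le BN$, at most $CN/n^2$ sites have $|q_l|>n$. So for large $N$ every arc contains at least $N/(4L)$ available sites. Given the sites outside $\mathcal O$, those in $\mathcal O$ are independent. By Lemma \ref{Ltrap}, the probability that some arc has that many available sites but no trapped particle is at most
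\[
L\,(1-N^{-1/2})^{N/(4L)}\longrightarrow0 .
\]
Hence, with probability tending to one, $H\le BN$ and there are trapped particles $j_1,\dots,j_L$, one in each arc.

Let $T=\exp(c\log^2N)$ with $c=1/(8C_1^2)$. Then $wN^{3/2}T\to0$, so Lemma \ref{Ldet} applies at every $j_i$. The energy in each segment $(j_i,j_{i+1}]$ therefore changes by at most $2$ up to time $T$. These segments cover the ring and have length at most $3N/L$. Replace $\varphi$ on each segment by one of its values there, and recall that $e_j\ge0$. We obtain, for all $t\le T$,
\[
\Big|\frac1N\sum_j\varphi(j/N)\big(e_j(t)-e_j(0)\big)\Big|
\le2B\sup_{|x-y|\le3/L}|\varphi(x)-\varphi(y)|+\frac{2L\|\varphi\|_\infty}N .
\]
Let $N\to\infty$ and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
It suffices to consider large $t$, since $\sigma^2(t)\le Ct^2$ by \eqref{var}. Fix a small $\nu>0$. Choose $s\in(2,4]$ and $\tau\in(0,1)$ with $(1-\tau)/s=(1-\nu)/2$. Condition \eqref{B1} follows from \eqref{rb} and the boundedness of $u_j$.

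Since $\mu_j\le1$, H\"older's inequality and Lemma \ref{Lres} give, for $j\in\{-1,0\}$,
\[
\E\big(\mathbf 1_{\{e_0\ge K-C_0\}}\,\mu_j^s\Lambda_j^{3s}\big)\le(Cm_K)^{1-\tau}\big(\E\Lambda_j^{3s/\tau}\big)^\tau .
\]
By \eqref{gN}, condition \eqref{B2} holds with $\delta^2=C_\nu m_K^{1-\nu}$, where we may take $C_\nu\ge1$. By \eqref{g1} and independence,
\[
\E\prod_{l=0}^{R-1}(1-g_l)\le(1-ce^{-\alpha K})^R .
\]
For large $K$ we have $\delta^s\ge e^{-K^2}$. So \eqref{B3} holds with $R=\lceil CK^2e^{\alpha K}\rceil$, and Proposition \ref{P} yields
\[
\sigma^2(t)\le C_\nu K^{10}\big(e^{3\alpha K}+t^2m_K^{1-\nu}e^{5\alpha K}\big).
\]

If $a=1$, take $e^K=t^4$. Then $m_K=t^{-2-8\alpha}$, and the right side is at most
\[
C_\nu(\log t)^{10}\,t^{12\alpha+(2+8\alpha)\nu}.
\]
Since $\nu$ is arbitrary, this is the first assertion.

If $a=2$, take $\nu=\frac12$ and $K=4\sqrt{\log t}$. Then $t^2m_K^{1/2}=1$, and $\sigma^2(t)\le e^{C\sqrt{\log t}}$.
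\end{proof}

\end{document}
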